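\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}

\title[Global regularity for the Landau equation in one space dimension]{Global regularity for the Landau and Vlasov--Poisson--Landau equations in one space dimension}
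\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inhomogeneous Landau equation with one space variable and three velocity variables has a unique global smooth solution for every positive Schwartz initial datum, whenever the collision kernel has bounded cross section and satisfies mild structural conditions. No smallness and no bound on the hydrodynamic quantities is assumed. The result covers the hard potential $\gamma=1$ and the Coulomb kernel with its velocity-dependent Coulomb logarithm. It extends to the repulsive Vlasov--Poisson--Landau system.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the solutions of the inhomogeneous Landau equation that have planar symmetry. They satisfy
\begin{equation}\label{e:L}
\partial_t f+v_1\partial_x f=Q(f,f),\qquad (t,x,v)\in\R_+\times\T\times\R^3,
\end{equation}
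where $\T=\R/\mathbb Z$ and
\[
Q(g,f)=\nabla_v\cdot\int_{\R^3}a(v-w)\big[g(w)\nabla f(v)-f(v)\nabla g(w)\big]\dd w,\qquad a(z)=\alpha(|z|)\big(|z|^2\,\mathrm{Id}-z\otimes z\big).
\]
Up to a constant, $\alpha(r)/r$ is the momentum-transfer cross section at relative speed $r$. The usual power laws are $\alpha(r)=r^\gamma$, $\gamma\in[-3,1]$. The basic question, with or without symmetry, is whether large smooth data can produce a singularity in finite time.

For $x$-dependent data, smooth solutions are known to exist for a short time \cite{HST,Chat,Flynn}, and for all time near a Maxwellian \cite{Guo02,Guo12} or near vacuum \cite{Luk}. For large data there are renormalized solutions \cite{Villani}, and a regularity theory that is conditional on bounds for the hydrodynamic quantities \cite{GIMV,CSS,HS} or for a weighted supremum norm \cite{GHS}. In the space homogeneous case there is no blow-up. This is due to Desvillettes and Villani \cite{DV} for hard potentials, and to Guillen and Silvestre \cite{GS} in the range that includes the Coulomb potential. The Fisher information used in \cite{GS} is not monotone under free transport.

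Bedrossian, Gualdani and Snelson \cite{BGS} proposed to examine the possible singularities of the inhomogeneous equation one family at a time, and they excluded approximately self-similar ones with decaying profiles. It has since been shown that singularities do occur in three space dimensions for $\gamma\in(\sqrt3,2]$, both for the Landau equation \cite{BCGJVY} and for the cutoff Boltzmann equation \cite{JSWZZ}. Global smoothness for arbitrary data has been proved for two variants of the Landau equation. In the first, collisions are delocalized in space \cite{fuzzy}. In the second, the Pauli principle supplies an upper bound for $f$ \cite{GH}. For the classical operator with local collisions we know of no such theorem, even under planar symmetry.

More is known about the one-dimensional Boltzmann equation with angular cutoff. Tartar \cite{Tartar} and Bony \cite{Bony} treated discrete velocity models. Arkeryd \cite{Arkeryd}, Cercignani \cite{Cer}, and Biryuk, Craig and Panferov \cite{BCP} treated continuous velocities, under restrictions on the kernel. Very recently Zhu \cite{Zhu} obtained unconditional pointwise bounds for hard spheres, which is the earlier result closest to ours. With a cutoff, $Q$ splits into a gain term and a loss term, and one can integrate along straight characteristics. Neither is possible for the Landau operator.

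We show that, under planar symmetry, no singularity of any kind can form if the cross section is bounded. Precise statements are in Section \ref{s:main}.

\medskip
\noindent\textbf{Summary of the main theorem.} \emph{Suppose that $\alpha(r)\le Cr$ and that $\alpha$ satisfies the structural conditions \eqref{e:H1}--\eqref{e:H2}. Then every positive Schwartz function on $\T\times\R^3$ is the initial value of a unique global smooth solution of \eqref{e:L}.}
\medskip

In the last section we prove the same statement for the Vlasov--Poisson--Landau system of a plasma with a neutralizing background of density $\bar\rho=\iint f$:
\begin{equation}\label{e:VPL}
\begin{split}
&\partial_tf+v_1\partial_xf+E\,\partial_{v_1}f=Q(f,f),\\
&\partial_xE=\kappa(\rho-\bar\rho),\qquad \int_\T E\dd x=0,\qquad \rho=\int_{\R^3} f\dd v,\qquad\kappa\ge0 .
\end{split}
\end{equation}

Two admissible kernels are of particular interest:
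\begin{equation}\label{e:examples}
\alpha(r)=r\qquad\text{and}\qquad \alpha(r)=\frac{\log(1+c_0r^4)}{r^3},\quad c_0>0 .
\end{equation}
The first is the hard potential $\gamma=1$. The second comes from Rutherford scattering when the impact parameter is cut off at a fixed screening length \cite{Chandra,BT}. The power law $r^{-3}$ is obtained from it by replacing the Coulomb logarithm with a constant.

The role of the condition $\alpha(r)\le Cr$ can be read from the scaling. If $\alpha=r^\gamma$, then \eqref{e:L} is invariant under $f\mapsto\lambda^{\beta+3+\gamma}f(\lambda^\beta t,\lambda^{1+\beta}x,\lambda v)$, and this map multiplies the mass by $\lambda^{\gamma-1}$. Concentration at small velocities is therefore critical with respect to mass if $\gamma=1$, and supercritical if $\gamma<1$. Both kernels in \eqref{e:examples} are exactly critical as $r\to0$. Our result does not cover the pure power laws with $\gamma<1$, nor solutions without symmetry. Those problems remain open.

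The proof uses an interaction functional of the type introduced by Glimm \cite{Glimm} and Bony \cite{Bony}. It counts how often two particles cross in $x$. As in \cite{Cer}, dissipation converts crossings into collisions, and as in \cite{Tartar}, the entropy makes the mass of a short interval small. The new difficulty is that the velocities diffuse, so two particles can cross many times. The resulting errors contain the weight $|v-u|^{-2}$. They must be absorbed by a diffusion that may act only along two-dimensional spheres, where Hardy's inequality fails by a logarithm. The main observation (Lemma \ref{l:hardy}) is that an $L\log L$ bound compensates for exactly this logarithm. It gives first a finite total collision rate. It then gives $L^p$ bounds that lose only a small power of $\|f\|_{L^\infty}$. An iteration which needs no lower bound on the density closes the argument.

\section{Main results}\label{s:main}

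We assume that $\alpha\in C^1((0,\infty))$ is positive and that there is $N\ge1$ for which two conditions hold. The first bounds the cross section and the local oscillation of $\alpha$:
\begin{equation}\label{e:H1}
\alpha(r)\le Nr,\qquad r|\alpha'(r)|\le N\alpha(r),\qquad \alpha(1)\ge1/N .
\end{equation}
The second restricts its behavior at infinity:
\begin{equation}\label{e:H2}
r^2\alpha(r)\le NR^2\big(1+\alpha(R)\big)\qquad\text{for }R\ge\max(r,1).
\end{equation}
Condition \eqref{e:H2} holds if $\alpha$ is bounded, or if $r^2\alpha(r)$ is nondecreasing. We will often use the following consequence of \eqref{e:H1}:
\begin{equation}\label{e:doubling}
\alpha(r)\le\alpha(r')\max(r/r',r'/r)^N .
\end{equation}

Let $\cS$ be the space of smooth functions on $\T\times\R^3$ all of whose derivatives decay faster than any power of $|v|$. A \emph{smooth solution} on a time interval $I$ is a positive solution $f\in C^\infty(I;\cS)$.

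\begin{theorem}\label{t:L}
Assume \eqref{e:H1} and \eqref{e:H2}, and let $f_0\in\cS$ be positive. Then \eqref{e:L} has a unique smooth solution on $[0,\infty)$ with $f(0)=f_0$. On $[0,T]$, each seminorm of $f(t)$ in $\cS$ is bounded by a constant that depends only on the seminorm, $N$, $T$ and $f_0$.
\end{theorem}

\begin{theorem}\label{t:VPL}
For every $\kappa\ge0$, the conclusion of Theorem \ref{t:L} holds for the system \eqref{e:VPL}, with constants that also depend on $\kappa$.
\end{theorem}

\begin{remark}
Besides \eqref{e:examples}, the theorems apply to $\alpha(r)=r(1+r)^{\gamma-1}$ for every $\gamma\le1$. Thus every soft or Coulomb behavior at large relative speed is allowed.
\end{remark}

\begin{remark}
Our bounds may grow very fast with $T$, and we make no claim about long-time behavior. The sign of $\kappa$ is used once, in \eqref{e:psidot}.
\end{remark}

Theorem \ref{t:L} is proved in Section \ref{s:L} and Theorem \ref{t:VPL} in Section \ref{s:VPL}.

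\subsection{Notation}
We set $\br v=(1+|v|^2)^{1/2}$, $\cT=\partial_t+v_1\partial_x$, $\|u\|_k=\sup_{x,v}\br v^k|u|$ and $\bar u=\int_\T u\dd x$. We fix the exponent
\[
m=2N+6 .
\]
Inside integrals, $z=v-w$, $\sigma=z/|z|$, $\alpha=\alpha(|z|)$, $f_*=f(t,x,w)$ and $F=ff_*$. Unless indicated otherwise, $\iint$ is taken over $(x,v)$ and $\iiint$ over $(x,v,w)$. The symbols $\nabla$ and $D^2$ refer to the velocity. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Constants denoted by $C$, or implied by $\lesssim$, may depend on $N$, $T$, $f_0$ and the exponents under discussion, but not otherwise on $\alpha$. We write $\lesssim_N$ or $\lesssim_{N,p}$ when they depend only on the indicated parameters.

\section{Proof of Theorem \ref{t:L}}\label{s:L}

Until Section \ref{s:end}, $f$ is a smooth solution on $[0,T]$. All our constants remain bounded when $T$ does.

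\subsection{Preliminary lemmas}
Since $\operatorname{div}a(z)=-2\alpha z$, we have
\[
Q(g,f)=\nabla\cdot\big(A[g]\nabla f-b[g]f\big)=A[g]:D^2f+c[g]f,
\]
where $A[g]=a*g$, $b[g]=-2(\alpha z)*g$ and $c[g]=-\operatorname{div}b[g]=2(3\alpha+|z|\alpha')*g$. We write $A,b,c$ when $g=f$. Note that $|c|\le m\,\alpha*f$. Integration by parts gives
\begin{equation}\label{e:weak}
\int Q(f,f)\varphi\dd v=\iint\big(a(z):D^2\varphi(v)-4\alpha z\cdot\nabla\varphi(v)\big)F\dd v\dd w .
\end{equation}
Symmetrizing the second term in $v$ and $w$, we obtain
\begin{equation}\label{e:weak2}
\Big|\int Q(f,f)\varphi\dd v\Big|\lesssim_N\iint\alpha|z|^2F\,\sup_{[v,w]}|D^2\varphi|\dd v\dd w .
\end{equation}
For $\Omega=\br v^k$, a direct computation shows that
\begin{equation}\label{e:weight}
a(z):D^2\Omega-4\alpha z\cdot\nabla\Omega=\alpha\,\Omega\Big(2k\,\frac{\br w^2-\br v^2}{\br v^2}+k(k-2)\frac{|v\wedge w|^2}{\br v^4}\Big).
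\end{equation}

Mass, momentum and energy are conserved, and $\frac{\mathrm d}{\mathrm dt}\iint f\log f=-D$, where
\begin{equation}\label{e:D}
D(t)=8\iiint\alpha\,\big|\nabla_\sigma\sqrt F\big|^2=4\iint A\nabla\sqrt f\cdot\nabla\sqrt f-\iint cf .
\end{equation}
Here $\nabla_\sigma$ is the gradient on $\mathbb S^2$, with $v+w$ and $|z|$ held fixed. Consequently,
\begin{equation}\label{e:basic}
\sup_{[0,T]}\iint\big(\br v^2+|\log f|\big)f+\int_0^TD\dd t\lesssim1 .
\end{equation}
We will also use the quantities
\[
M_k=\iint\br v^kf,\qquad \cB_k=\iiint\alpha|z|^2\big(\br v^{k-2}+\br w^{k-2}\big)F,\qquad\cC=\iiint\alpha F,\qquad J=D+\cC+\cB_2 .
\]

The first lemma is a polynomial barrier estimate of the kind used in \cite{GHS}.

\begin{lemma}\label{l:max}
Let $k\ge m$ and $u\in C^1([t_0,t_1];\cS)$. Then, for $t\in[t_0,t_1]$,
\[
\|u(t)\|_k\le\|u(t_0)\|_k+\int_{t_0}^t\Big(C\|f\|_m\|u\|_k+\|\cT u-Q(f,u)\|_k\Big)\dd s .
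\]
\end{lemma}

\begin{proof}
Let $\omega=\br v^{-k}$. Since $\br v^2\le2\br w^2+2|z|^2$,
\[
\frac{a(z):D^2\omega}{\omega}=\alpha\Big(-2k\frac{|z|^2}{\br v^2}+k(k+2)\frac{|v\wedge w|^2}{\br v^4}\Big)\le-k\alpha+C\alpha\frac{\br w^2}{\br v^2}\le-k\alpha+C\br w^3 .
\]
As $c\le k\,\alpha*f$, this gives $Q(f,\omega)\le C\|f\|_m\,\omega$. The claim follows by evaluating the equation for $u$ at an extremum of $u/\omega$.
\end{proof}

Next we introduce the interaction functional. For $0<\ell\le\frac12$, let $S_\ell$ be the odd $1$-periodic function equal to $\frac12(1-x/\ell)_+$ on $(0,\frac12]$. Then $S_\ell'=\delta_0-\frac1{2\ell}\one_{|x|<\ell}$. Given $\psi(v,w)$, define
\[
\cI_\ell(\psi;g_1,g_2)=\int S_\ell(x-y)\,\psi(v,w)\,g_1(x,v)\,g_2(y,w)\dd x\dd y\dd v\dd w .
\]
Integration by parts in $x$ and $y$ gives the following identity.

\begin{lemma}\label{l:inter}
If $g_1,g_2$ are $C^1$ and decay rapidly in $v$, and $\psi$ grows at most polynomially, then
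\begin{align*}
\frac{\mathrm d}{\mathrm dt}\cI_\ell(\psi;g_1,g_2)={}&\iiint z_1\psi\,g_1(x,v)g_2(x,w)-\frac1{2\ell}\int_{|x-y|<\ell}z_1\psi\,g_1(x,v)g_2(y,w)\\
&+\cI_\ell(\psi;\cT g_1,g_2)+\cI_\ell(\psi;g_1,\cT g_2).
\end{align*}
\end{lemma}

We call the first term on the right the \emph{local term}, the second the \emph{mean term}, and the last two the \emph{source terms}. For $\ell=\frac12$, the integral in the mean term is $\iint z_1\psi\,\bar g_1(v)\bar g_2(w)\dd v\dd w$. If $\psi=z_1$ and $g_1=g_2=f$, the source terms vanish by the conservation laws, and we recover Bony's estimate
\begin{equation}\label{e:bony}
\int_0^T\iiint z_1^2F\lesssim1 .
\end{equation}

The local term does not see pairs with $z_1=0$. The next lemma recovers them from the dissipation.

\begin{lemma}\label{l:equator}
Let $0<s\le\frac14$, let $\Sigma\subset\mathbb S^2$ be measurable, and let $\Sigma'$ be its closed $3s$-neighborhood. For $\varphi\in C^1(\mathbb S^2)$ we have, with an absolute constant,
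\[
\int_\Sigma\varphi^2\lesssim s^{-2}\int_{\Sigma'}\sigma_1^2\varphi^2+s^2\int_{\Sigma'}|\nabla_\sigma\varphi|^2 .
\]
\end{lemma}

\begin{proof}
Write $\sigma_1=\sin\theta$. The region $|\theta|\ge s$ is controlled by the first term. If a meridian meets $\Sigma\cap\{|\theta|<s\}$, then its arc $-s\le\theta\le2s$ lies in $\Sigma'$. On this arc,
\[
\int_{-s}^s\varphi^2\dd\theta\le4\int_s^{2s}\varphi^2\dd\theta+12s^2\int_{-s}^{2s}|\partial_\theta\varphi|^2\dd\theta .
\]
Integrate over these meridians.
\end{proof}

We come to the key inequality. For $g\ge0$ on $\R^3$ and $\lambda\in(0,1]$, set
\[
U_g(v)=\int_{|v-u|\le2}\frac{g(u)}{|v-u|}\dd u,\qquad g^\sharp(v)=\int_{B_4(v)}g,\qquad[g]_\lambda=\lambda+\int g\log\Big(e+\frac g\lambda\Big).
\]

\begin{lemma}\label{l:hardy}
For every $w\in\R^3$ and $\varphi\in C^1(\R^3)$ we have, with an absolute constant,
\[
\int\alpha|z|^2\,U_g^2\,\varphi^2\dd v\lesssim[g]_\lambda^2\int a(z)\nabla\varphi\cdot\nabla\varphi\dd v+[g]_\lambda\int\alpha\br z^2g^\sharp\varphi^2\dd v .
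\]
\end{lemma}

\begin{proof}
The points $u$ with $g(u)\le\lambda/|v-u|$ contribute at most $C\lambda$ to $U_g(v)$. At the other points, $\log(8/|v-u|)\lesssim\log(e+g(u)/\lambda)$. Hence
\begin{equation}\label{e:U}
U_g(v)\lesssim\lambda+\int g(u)\log\Big(e+\frac{g(u)}\lambda\Big)H(|v-u|)\dd u,\qquad H(d)=\frac{\one_{d\le2}}{d\log(8/d)} .
\end{equation}
The same splitting shows that
\begin{equation}\label{e:logpot}
\int_{|u-u'|\le4}g(u')\log\frac{16}{|u-u'|}\dd u'\lesssim[g]_\lambda\qquad\text{for all }u .
\end{equation}

Let $\Gamma=\partial B_r(w)$ and $r_0=\min(r,1)$. Cover $\Gamma$, with bounded overlap, by caps $P=\Gamma\cap B_{r_0}(p)$ with $p\in\Gamma$. After a dilation by $1/r_0$, these caps are uniformly bi-Lipschitz to the unit disk. Let $\varphi_P$ be the average of $\varphi$ on $P$.

We use Leray's inequality \cite{Leray} in the form $\int_{\R^2}\phi^2H(|y|)^2\dd y\lesssim\|\phi\|_{H^1(\R^2)}^2$. The function $H$ is nonincreasing, and $r_0H(r_0d)\le H(d)$ for $d\le2$. Moreover, if $u_P\in\overline P$ is nearest to $u$, then $|v-u|\ge|v-u_P|/2$ for $v\in P$. Together with Sobolev extension and Poincar\'e's inequality, these facts give
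\[
\int_P(\varphi-\varphi_P)^2H(|v-u|)^2\lesssim\int_P|\nabla_\Gamma\varphi|^2\qquad\text{uniformly in }u\in\R^3 .
\]
By \eqref{e:U} and Minkowski's inequality,
\[
\int_P(\varphi-\varphi_P)^2U_g^2\lesssim[g]_\lambda^2\int_P|\nabla_\Gamma\varphi|^2 .
\]

It remains to treat the average. The part of $\Gamma$ inside any ball of radius $d$ has area $O(d^2)$. A dyadic decomposition therefore gives
\[
\int_{\Gamma\cap B_2(u)\cap B_2(u')}\frac1{|v-u||v-u'|}\lesssim\one_{|u-u'|\le4}\log\frac{16}{|u-u'|} .
\]
With \eqref{e:logpot}, this yields $\int_PU_g^2\lesssim[g]_\lambda\inf_Pg^\sharp$. Since $\varphi_P^2\lesssim r_0^{-2}\int_P\varphi^2$, summing over the caps gives
\[
\int_\Gamma U_g^2\varphi^2\lesssim[g]_\lambda^2\int_\Gamma|\nabla_\Gamma\varphi|^2+[g]_\lambda\, r_0^{-2}\int_\Gamma g^\sharp\varphi^2 .
\]
Multiply by $\alpha(r)r^2$ and integrate in $r$. The lemma follows because $a(z)\nabla\varphi\cdot\nabla\varphi=\alpha r^2|\nabla_\Gamma\varphi|^2$ and $r/r_0\le\br r$.
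\end{proof}

\begin{lemma}\label{l:source}
If $|\nabla\Xi(x,v)|\le U_g(v)$, then $\big|\iint Q(f,f)\,\Xi\big|\lesssim_N[g]_1(DJ)^{1/2}$.
\end{lemma}

\begin{proof}
We have $Q(f,f)=\nabla\cdot\int a(z)(\nabla_v-\nabla_w)F\dd w$. By Cauchy--Schwarz, the square of the left side is at most $2D\iiint\alpha|z|^2U_g^2F$. Apply Lemma \ref{l:hardy} with $\varphi=\sqrt f$, and use $g^\sharp\le[g]_1$ and the second expression in \eqref{e:D}.
\end{proof}

\subsection{Moments and the collision rate}

\begin{proposition}\label{p:moments}
For every $k\ge2$, we have $\sup_{[0,T]}M_k+\int_0^T\cB_k\dd t\lesssim1$.
\end{proposition}

\begin{proof}
We may assume $k\ge N+4$. Put $L=2\sqrt k$. The sum of \eqref{e:weight} and the same expression with $v$ and $w$ exchanged is
\[
\alpha\Big(-2k\big(\br v^{k-2}-\br w^{k-2}\big)\big(\br v^2-\br w^2\big)+k(k-2)|v\wedge w|^2\big(\br v^{k-4}+\br w^{k-4}\big)\Big).
\]
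This is at most $-\frac k2\alpha\br v^k$ if $\br v\ge L\br w$. It is at most $C\alpha|z|^2\br v^{k-2}$ if $1/L\le\br w/\br v\le L$, because $|v\wedge w|\le|z||w|$.

Let $I=[t_0,t_1]$ with $|I|\le1$, and let $X=\sup_IM_k+\int_I\cB_k$. Below, $V$ ranges over $1,2,4,\dots$. By \eqref{e:weak},
\begin{equation}\label{e:X}
X\lesssim M_k(t_0)+\sum_VV^{k-2}\Pi_V,\qquad\Pi_V=\int_I\iiint_{\Sigma_V}\alpha|z|^2F,
\end{equation}
where $\Sigma_V=\{V\le\br v<2V,\ 1/L\le\br w/\br v\le L\}$.

\emph{Step 1: crossings in a shell.} Let $0\le\chi_V\le1$ be equal to $1$ on $\{V/2L\le\br v\le3LV\}$ and supported in the shell $\{V/4L\le\br v\le4LV\}$, with $|D^j\chi_V|\lesssim V^{-j}$. Let $\mu_V(t)$ be the mass of $f(t)$ in this shell, and let $\mu^*_V=\sup_I\mu_V$. Let $n_V(t)$ be the integral of $\alpha|z|^2F$ over $\{\max(\br v,\br w)\ge V/4L\}$. Define
\[
e_V=\frac1V\int_In_V+V\Big(\mu_V(t_0)+\mu_V(t_1)+\int_I\mu_V\Big).
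\]
Then
\begin{equation}\label{e:eV}
\sum_VV^{k-1}e_V\lesssim X,\qquad\mu^*_V\lesssim\min(V^{-2},XV^{-k}).
\end{equation}
We will estimate
\[
Y_V=\int_I\iiint\chi_V(v)\chi_V(w)z_1^2F,\qquad Z_V=\int_I\iint\chi_V(v)z_1^2\,\bar f(v)\bar f(w)\dd v\dd w\dd t .
\]
Apply Lemma \ref{l:inter} with $\psi=z_1$ and $\ell=\frac12$, first to the pair $(\chi_Vf,\chi_Vf)$ and then to $(\chi_Vf,f)$. This gives the first two of the inequalities
\begin{equation}\label{e:YZ}
Y_V\lesssim\mu^*_V(Z_V+e_V),\qquad Z_V\lesssim\int_I\iiint\chi_V(v)z_1^2F+e_V,\qquad Z_V\lesssim Ve_V .
\end{equation}
Indeed, the source terms are controlled by \eqref{e:weak2}, which yields
\[
\int\Big|\int Q(f,f)\chi_V(v)(v_1-u_1)\dd v\Big|\dd x\lesssim\br u\,\frac{n_V}V\quad\text{for all }u,
\]
and the same bound without the factor $\br u$ when $|u|\lesssim V$. The mean term of the first pair is $\lesssim\mu^*_VZ_V$. To see this, average the inequality $z_1^2\le2(v_1-u_1)^2+2(w_1-u_1)^2$ against $\bar f(u)\dd u$. The third inequality in \eqref{e:YZ} follows from the energy bound.

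In particular $Y_V\lesssim e_V/V$, while $Y_V\lesssim1$ by \eqref{e:bony}. Therefore, for every $V_*\ge1$,
\begin{equation}\label{e:Ysum}
\mathcal Y:=\sum_VV^{k-1}Y_V\lesssim C(V_*)+X/V_* .
\end{equation}

\emph{Step 2: from crossings to collisions.} Let $K\ge1$. On each sphere where $v+w$ and $|z|$ are fixed, apply Lemma \ref{l:equator} to $\sqrt F$ and the set $\Sigma_V$, with
\[
s=\min\Big(\frac1{12L^2},\ \frac{(KXV^{2-k})^{1/2}}{|z|}\Big).
\]
On the $3s$-neighborhood of $\Sigma_V$ we have $\chi_V(v)=\chi_V(w)=1$. There we also have $\alpha\lesssim V$, and $\alpha|z|^2\lesssim V^2(1+\alpha(V))$ by \eqref{e:H2} and \eqref{e:doubling}. The shells have bounded overlap, so
\[
\sum_VV^{k-2}\Pi_V\lesssim KX\int_ID+\mathcal Y+\sum_VV^{k-2}\,\frac{V^k(1+\alpha(V))}{KX}\,Y_V .
\]
By \eqref{e:eV}, \eqref{e:YZ} and $\alpha(V)\lesssim V$, the last sum is
\[
\lesssim\frac1K\sum_VV^{k-2}(1+\alpha(V))(Z_V+e_V)\lesssim\frac1K\Big(X+\int_I\iiint\br v^{k-2}\alpha(\br v)\,z_1^2F\Big).
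\]
Where $|z|\ge\br v/2$, \eqref{e:doubling} gives $\br v^{k-2}\alpha(\br v)\lesssim\alpha(|z|)(\br v^{k-2}+\br w^{k-2})$, so this region contributes $\lesssim X$ to the last integral. Every other pair $(v,w)$ lies in some $\Sigma_V$, and these pairs contribute $\lesssim\mathcal Y$.

Returning to \eqref{e:X} and using \eqref{e:Ysum}, we find
\[
X\lesssim M_k(t_0)+C(V_*)+\Big(K\int_ID+\frac1K+\frac1{V_*}\Big)X .
\]
Fix $K$ and $V_*$ large. Then $X\lesssim M_k(t_0)+1$ whenever $\int_ID$ is below a fixed threshold. By \eqref{e:basic}, a bounded number of such intervals cover $[0,T]$.
\end{proof}

Small relative velocities are handled by the multiplier
\begin{equation}\label{e:psi0}
\psi^0=\chi(|z|)\frac{z_1}{|z|},\qquad|\psi^0|\le1,\qquad|\nabla_z\psi^0|\lesssim_N\frac{\one_{|z|\le2}}{|z|} .
\end{equation}
By \eqref{e:H1}, $\alpha\sigma_1^2\le Nz_1\psi^0$ for $|z|\le1$. This is where the bound on the cross section at low speed is essential.

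\begin{proposition}\label{p:rate}
We have $\int_0^TJ\dd t\lesssim1$.
\end{proposition}

\begin{proof}
Lemma \ref{l:equator} with $s=\frac14$ gives $J\lesssim D+\cB_2+\iiint z_1\psi^0F$. Apply Lemma \ref{l:inter} with $\psi=\psi^0$, $\ell=\frac12$ and $g_1=g_2=f$. The functional and the mean term are bounded. Each source term has the form $\iint Q(f,f)\Xi$ with $|\nabla\Xi|\lesssim U_{\bar f}$. Moreover $[\bar f]_1\lesssim1$, by Jensen's inequality and \eqref{e:basic}. Lemma \ref{l:source} and Proposition \ref{p:moments} now give
\[
\int_0^TJ\lesssim1+\Big(\int_0^TD\Big)^{1/2}\Big(\int_0^TJ\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{An $L^p$ bound with a small loss}
In this subsection and the next, $I=[t_0,t_1]\subset[0,T]$, $|I|\le1$, and
\[
M=\sup_{t\in I}\|f(t)\|_m .
\]
Constants may now depend also on an upper bound for $\|f(t_0)\|_{m+1}$, but never on $M$.

\begin{proposition}\label{p:Lp}
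For each $p\ge4$ there is $\eta\in(0,1)$, depending only on $N$ and $p$, such that $\int_IJ\le\eta$ implies
\[
\sup_I\iint(\br v^mf)^p\lesssim1+M .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: short intervals carry little mass and little entropy.} Let
\[
g_{t,x}(w)=\int_{|y-x|<\ell}f(t,y,w)\dd y,\qquad\varepsilon=\sup_{t\in I,\,x\in\T}\int\br w^5g_{t,x}\dd w .
\]
By \eqref{e:basic}, $\int g_{t,x}\lesssim\ell R^4+1/\log R$ for every $R\ge2$. By Cauchy--Schwarz and the bound on $M_{10}$, we get $\varepsilon\to0$ as $\ell\to0$, at a controlled rate.

Let $\Lambda_0=\|f(t_0)\|_0$ and $\beta(s)=(s\log(s/\Lambda_0)-s+\Lambda_0)\one_{s>\Lambda_0}$. Discarding the dissipation,
\[
\frac{\mathrm d}{\mathrm dt}\iint\beta(f)\le\iint b\cdot\nabla(f-\Lambda_0)_+=\iint c\,(f-\Lambda_0)_+\le m\,\cC .
\]
Thus $\iint\beta(f)\le m\eta$ on $I$. Suppose that $2\ell\Lambda_0\le\eta$. By Jensen's inequality and the bound $s\log(e+s/\Lambda_0)\le3s+\beta(s)$,
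\begin{equation}\label{e:small}
[g_{t,x}]_\eta\le\eta+\int_{|y-x|<\ell}\int f\log\Big(e+\frac{2\ell f}\eta\Big)\dd w\dd y\lesssim_N\eta+\varepsilon .
\end{equation}

\emph{Step 2: the weighted estimate.} Put $k=mp$, $\Omega=\br v^k$, $u=f^{p/2}$, $h=\Omega f^p$ and $\varphi=\sqrt h$. Let $\Theta$ be any smooth function with values in $[\frac12,\frac32]$ and bounded gradient. Define
\[
\cD=\iint A\nabla\varphi\cdot\nabla\varphi,\qquad\cW=\iiint\alpha\Big(1+\frac{\br w^2}{\br v^2}\Big)hf_*,\qquad\cR=\iiint\alpha|z|^2|\nabla\Theta|^2hf_* .
\]
We have $\cT f^p=\nabla\cdot(A\nabla f^p-bf^p)-\frac{4(p-1)}pA\nabla u\cdot\nabla u+(p-1)cf^p$. Therefore
\begin{align*}
\iint\Theta\,\cT h={}&-\frac{4(p-1)}p\iint\Theta\Omega\,A\nabla u\cdot\nabla u+\iint\Theta f^p\big(A:D^2\Omega+2b\cdot\nabla\Omega+(p-1)c\,\Omega\big)\\
&+\iint\big(-2\Omega uA\nabla u+f^p\Omega\, b+f^pA\nabla\Omega\big)\cdot\nabla\Theta .
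\end{align*}
By \eqref{e:weight} and $(p-1)c\le k\,\alpha*f$, the second integral is at most $\iiint\Theta\,\alpha(-k+k^2\br w^2/\br v^2)hf_*$. In the third we use Young's inequality, together with
\[
|b\cdot\nabla\Theta|\le\int\alpha\big(1+|z|^2|\nabla\Theta|^2\big)f_*\dd w,\qquad a(z)\nabla\log\Omega\cdot\nabla\log\Omega\le k^2\alpha\frac{\br w^2}{\br v^2} .
\]
The last inequality also allows us to replace $\Omega A\nabla u\cdot\nabla u$ by $\frac12A\nabla\varphi\cdot\nabla\varphi$. We obtain, for some $L\ge1$ and $C_1$ depending only on $N$ and $p$,
\begin{equation}\label{e:Lp1}
\iint\Theta\,\cT h\le-\tfrac12\cD-\cW+\iiint\alpha\Big(L^2\frac{\br w^2}{\br v^2}-1\Big)hf_*+C_1\cR .
\end{equation}

The factor $L^2\br w^2/\br v^2-1$ is positive only if $|z|\le2L\br w$. It is $\lesssim_{N,p}\varpi$, where $\varpi=1$ for $|z|\le1$, $\varpi=\br w^2$ for $1<|z|\le2L\br w$, and $\varpi=0$ otherwise. Set
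\[
\psi=\psi^0+\psi^1,\qquad\psi^1=z_1\br w^4\,\chi\Big(\frac{\br v}{3L\br w}\Big),
\]
so that $\alpha\varpi^2\sigma_1^2\le Nz_1\psi$. Apply Lemma \ref{l:equator} to $\varphi$ on the spheres centered at $w$, with $s=s_0\varpi^{-1/2}$ and $s_0=s_0(N,p)$ small. On these spheres $\alpha|\nabla_\sigma\varphi|^2=a(z)\nabla\varphi\cdot\nabla\varphi$. Hence \eqref{e:Lp1} becomes
\begin{equation}\label{e:Lp2}
\iint\Theta\,\cT h\le-\tfrac14\cD-\cW+K\iiint z_1\psi\,hf_*+C_1\cR,
\end{equation}
where $K$ depends only on $N$ and $p$.

\emph{Step 3: the choice of $\Theta$.} Take
\[
\Theta(t,x,v)=1-K\iint S_\ell(x-y)\psi(v,w)f(t,y,w)\dd y\dd w .
\]
The multiplier $\psi^1$ satisfies
\[
|\psi^1|+\br v|\nabla_v\psi^1|\lesssim_{N,p}\br w^5,\qquad|z_1\psi^1|\lesssim_{N,p}\br w^6,\qquad|D_w^2\psi^1|\lesssim_{N,p}\br w^3 .
\]
Together with \eqref{e:psi0}, this gives
\[
|\Theta-1|\lesssim_{N,p}\varepsilon,\qquad|\nabla\Theta|\lesssim_{N,p}U_{g_{t,x}}+\varepsilon\br v^{-1} .
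\]
Also $g_{t,x}^\sharp\lesssim_N\varepsilon\br v^{-2}$ and $\br z^2\lesssim_N\br v^2+\br w^2$. Lemma \ref{l:hardy} with $\lambda=\eta$ and \eqref{e:small} yield
\[
\cR\lesssim_{N,p}(\eta+\varepsilon)^2(\cD+\cW).
\]
If $\eta$ is small in terms of $N$ and $p$, and $\ell$ is then chosen small, we have $|\Theta-1|\le\frac12$ and $C_1\cR\le\frac14\cD+\cW$.

Let $Y=\iint\Theta h=\iint h-K\cI_\ell(\psi;h,f)$, which is comparable to $\iint h$. Differentiate $Y$ using Lemma \ref{l:inter}. The local term cancels the third term on the right of \eqref{e:Lp2}, and we are left with
\[
Y'\le C\ell^{-1}M_6\,Y+K\big|\cI_\ell(\psi^1;h,Q(f,f))\big|+K\big|\cI_\ell(\psi^0;h,Q(f,f))\big| .
\]
The middle term is $\lesssim\cB_5Y$ by \eqref{e:weak2}. The last term has the form $|\iint Q(f,f)\Xi|$ with $|\nabla\Xi|\lesssim_{N,p}U_{\bar h}$. Since $\bar h\le M^p$, Lemma \ref{l:source} bounds it by $C_2J(1+Y)\log(e+M)$, where $C_2$ depends only on $N$ and $p$. By Gr\"onwall's lemma and Proposition \ref{p:moments},
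\[
1+Y(t)\lesssim(1+Y(t_0))\,(e+M)^{C_2\eta} .
\]
It suffices to require also that $C_2\eta\le1$.
\end{proof}

\subsection{The pointwise bound}
We do not yet know that the density is bounded below, so the standard local boundedness estimates do not apply. However, where the density is small, so is the growth caused by collisions. We use this in an iteration of Moser--Alikakos type \cite{Ali}, with Lemma \ref{l:inter} in place of a velocity averaging lemma.

\begin{proposition}\label{p:moser}
There is $q_0\ge4$, depending only on $N$, such that
\[
M\lesssim(1+M)^{1/4}\Big(1+\sup_I\|\br v^{m+1}f\|_{L^{q_0}_{x,v}}\Big).
\]
\end{proposition}

\begin{proof}
Fix $v_0\in\R^3$ and $q\ge4$, and let $\Lambda=(e+M)\br{v_0}$. The letter $P$ denotes quantities of the form $C(q\Lambda)^{C'}$, where $C$ is independent of $q$ and $v_0$, and $C'$ depends only on $N$. It may change from line to line.

\emph{Step 1: the coefficients.} Let $\nu(t,x)=\int\br w^3f\dd w\lesssim M$. For $v\in B_1(v_0)$ we claim that
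\begin{equation}\label{e:coef}
|A|+|b|+|c|\le P\nu,\qquad A\gtrsim(\nu/\Lambda)^{C'}\,\mathrm{Id}.
\end{equation}
The first bound is immediate. For the second, let $R=C(e+M)/\nu\ge1$ with $C$ large. Since $f\le M\br w^{-7}$, the mass of $f(t,x,\cdot)$ in $B_R$ is $\gtrsim\nu R^{-3}$. Given a unit vector $\xi$, the points of $B_R$ within distance $d$ of the line $v+\R\xi$ carry mass $\lesssim Md^2R$. If $d^2$ is a small multiple of $R^{-5}$, at least half of the mass in $B_R$ lies outside this tube. There, $a(z)\xi\cdot\xi\ge d^2\alpha(|z|)$ and $d\le|z|\le R+|v_0|+1$. The claim follows from \eqref{e:doubling}.

\emph{Step 2: the energy inequality.} Let $\zeta=\chi(2|v-v_0|)$ and $g=\zeta\br{v_0}^{m+1}f/M_*$, where $M_*=1+2^{m+1}\|f(t_0)\|_{m+1}$. Then $g(t_0)\le1$. On the set $\{g>1\}$ we have $1/\zeta\lesssim\Lambda$ and
\[
\cT g=A:D^2g-\frac2\zeta A\nabla\zeta\cdot\nabla g+\tilde c\,g,\qquad|\tilde c|\le P\nu .
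\]
Let $\varphi=(g-1)_+^{q/2}$ and $h=\varphi^2$. Then $\cT h=\nabla\cdot\mathbf j+S$, where $\mathbf j=A\nabla h-bh$ and
\[
S=-\frac{4(q-1)}qA\nabla\varphi\cdot\nabla\varphi-\frac{4\varphi}\zeta A\nabla\zeta\cdot\nabla\varphi-ch+q\tilde c\,g(g-1)_+^{q-1}.
\]
By Young's inequality and \eqref{e:coef},
\begin{equation}\label{e:S}
S\le-A\nabla\varphi\cdot\nabla\varphi+P\nu\,(h+\one_{g>1}),\qquad|\mathbf j|+|S|\lesssim A\nabla\varphi\cdot\nabla\varphi+P(h+\one_{g>1}).
\end{equation}
Set
\[
\varrho=\int h\dd v,\qquad\cE=1+\sup_I\iint h+\int_I\iint A\nabla\varphi\cdot\nabla\varphi .
\]
Integrating the equation for $h$ gives $\cE\le P_0(1+\int_I\int\nu\varrho\dd x\dd t)$, where $P_0$ is of the form $P$. The part of the integral where $\nu<1/(2P_0)$ can be absorbed on the left. With $G=\{(t,x):\nu\ge1/(2P_0)\}$ and $\iota=\int|\nabla\varphi|^2\dd v$, we conclude from \eqref{e:coef} that
\begin{equation}\label{e:E}
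\cE\le P\Big(1+\int_G\varrho\Big),\qquad\int_G\iota\le P\cE .
\end{equation}

\emph{Step 3: a gain of integrability.} Let $\Sigma=\iint z_1^2h(v)h(w)\dd v\dd w$. Apply Lemma \ref{l:inter} with $\psi=z_1$, $\ell=\frac12$ and $g_1=g_2=h$. Since $|z_1|\le2$ on the support, \eqref{e:S} gives $\int_I\int\Sigma\le P\cE^2$. If $u_1$ is the mean of $v_1$ with respect to $h\dd v$, then
\[
\Sigma=2\varrho\int(v_1-u_1)^2h\dd v,\qquad\varrho=-2\int(v_1-u_1)\varphi\,\partial_{v_1}\varphi\dd v .
\]
Hence $\varrho^3\le2\Sigma\iota$, and so $\int_G\varrho^{3/2}\le P\cE^{3/2}$.

Let $n=\int\varphi\dd v$, and note that $n\lesssim\varrho^{1/2}$. Nash's inequality in $\R^3$ gives $\varrho\lesssim\iota^{3/5}n^{4/5}\lesssim\iota^{3/5}n^{1/5}\varrho^{3/10}$. By H\"older's inequality,
\[
\int_G\varrho\lesssim\Big(\int_G\iota\Big)^{3/5}\Big(\int_Gn\Big)^{1/5}\Big(\int_G\varrho^{3/2}\Big)^{1/5}\le P\,\cE^{9/10}\Big(\sup_I\iint\varphi\Big)^{1/5}.
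\]
With \eqref{e:E}, this shows that $y_q=1+\sup_I\iint(g-1)_+^q$ satisfies $y_q\le P\,y_{q/2}^2$.

Iterating along $q=2^jq_0$, we get $\sup(g-1)\lesssim\Lambda^{C'/q_0}y_{q_0}^{1/q_0}$. Choose $q_0\ge\max(4,4C')$ and evaluate at $v=v_0$:
\[
\br{v_0}^{m+1}f(t,x,v_0)\lesssim\Lambda^{1/4}\Big(1+\sup_I\|\br v^{m+1}f\|_{L^{q_0}}\Big).
\]
Divide by $\br{v_0}$ and take the supremum over $(t,x,v_0)$.
\end{proof}

\begin{proposition}\label{p:sup}
For every $k$, we have $\sup_{[0,T]}\|f(t)\|_k\lesssim1$.
\end{proposition}

\begin{proof}
Let $p=2q_0-1$, and let $\eta$ be given by Proposition \ref{p:Lp}. It depends only on $N$. By Proposition \ref{p:rate}, we can divide $[0,T]$ into a bounded number of intervals $I$ with $|I|\le1$ and $\int_IJ\le\eta$. Suppose that all the norms $\|f(t_0)\|_k$ are controlled at the left endpoint of one of them. On that interval, Propositions \ref{p:moments} and \ref{p:Lp} give
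\[
\iint(\br v^{m+1}f)^{q_0}\le\Big(\iint f^p\Big)^{1/2}M_{2(m+1)q_0}^{1/2}\lesssim(1+M)^{1/2}.
\]
Proposition \ref{p:moser} then yields $M\lesssim(1+M)^{3/8}$, so that $M\lesssim1$. Lemma \ref{l:max} with $u=f$ controls all the norms $\|f\|_k$ on $I$, and we can pass to the next interval.
\end{proof}

\subsection{Higher regularity}
The rest of the a priori analysis follows the scheme of \cite{HST,CSS,HS,IM}. We give the details because those papers treat other kernels.

\begin{lemma}\label{l:lower}
We have $f\gtrsim1$ on $[0,T]\times\T\times B_{1/2}$. Consequently $A$ is comparable, as a quadratic form, to the matrix $\bar A(v)$ defined by $\bar A(v)\xi\cdot\xi=\alpha(\br v)(|v\wedge\xi|^2+|\xi|^2)$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:sup}, $A$ and $c$ are bounded for $|v|\le2$. So $\tilde f=e^{Ct}f$ satisfies $\cT\tilde f\ge A:D^2\tilde f$ there. Suppose that $\tilde f(t_0)\ge\delta$ on $\T\times B_1$. Comparison with $\delta(1-|v|^2-C(t-t_0))$ gives $\tilde f\ge\delta/4$ for $|v|\le\frac12$ and $t_0\le t\le t_0+\tau$, with $\tau$ independent of $\delta$. During this time, $A\gtrsim\delta\,\mathrm{Id}$ for $|v|\le2$. If $\mu$ is large depending on $\delta$, then
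\[
\frac\delta4\Big(\exp\big(-\mu|v|^2-4\mu(t_0+\tau-t)/\tau\big)-e^{-4\mu}\Big)
\]
is a subsolution in $\frac12\le|v|\le2$ and lies below $\tilde f$ on the parabolic boundary. This gives a positive lower bound on $\T\times B_1$ at time $t_0+\tau$. A bounded number of such steps proves the first claim.

For the second, write $A\xi\cdot\xi=\int\alpha|z\wedge\xi|^2f_*\dd w$. The lower bound follows by restricting to $w\in B_{1/2}$. The upper bound follows from $\alpha(|z|)\lesssim\alpha(\br v)\br w^N$ and Proposition \ref{p:sup}.
\end{proof}

The same barriers, on larger annuli, show that a nonnegative solution in $C^\infty([0,T];\cS)$ with positive initial value is positive everywhere.

We quote two interior estimates. Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r\subset\R\times\R^3\times\R^3$, and let $\tilde A$ be symmetric and uniformly elliptic on $Q_1$.
\begin{enumerate}
\item[(i)] \cite{GIMV} If $(\partial_s+\xi\cdot\nabla_y)u=\nabla_\xi\cdot(\tilde A\nabla_\xi u)+B\cdot\nabla_\xi u+S$ in $Q_1$ with $B$ bounded, then a H\"older norm of $u$ in $Q_{1/2}$ is at most $C(\|u\|_{L^\infty(Q_1)}+\|S\|_{L^\infty(Q_1)})$.
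\item[(ii)] \cite{HS,IM} If $(\partial_s+\xi\cdot\nabla_y)u=\tilde A:D^2_\xi u+B\cdot\nabla_\xi u+S$ classically in $Q_1$ with $\tilde A,B,S\in C^\vartheta$, then H\"older norms of $\nabla_\xi u$ and $D^2_\xi u$ in $Q_{1/2}$ are at most $C(\|u\|_{L^\infty(Q_1)}+\|S\|_{C^\vartheta(Q_1)})$.
\end{enumerate}
The constants and exponents depend only on the stated bounds for the coefficients. On $Q_1$, kinetic and Euclidean H\"older continuity are equivalent up to a change of exponent.

Call a function on $[0,T]\times\T\times\R^3$ \emph{decaying} if it is $O(\br v^{-k})$ for every $k$. Call it \emph{regular} if, in addition, for some $\vartheta>0$ its $C^\vartheta_{t,x,v}$ seminorm over $\{|v-v_0|\le1\}$ is $O(\br{v_0}^{-k})$ for every $k$. In both definitions, the bounds must depend only on $N$, $T$ and $f_0$.

\begin{lemma}\label{l:linear}
Let $u=\partial_x^j\partial_v^\beta f$ and $S=\cT u-A:D^2u$. If $u$ and $S$ are decaying, then $u$ is regular. If, in addition, $S$ and $f$ are regular, then so are $\nabla u$ and $D^2u$.
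\end{lemma}

\begin{proof}
For $t\in[-1,0]$, set $A(t)=A[f_0]$ and $u(t)=u(0)+t\,\partial_tu(0)$, and define $S$ by the same formula. Then $S$ is continuous across $t=0$, and for $t\le0$ its bounds and those of its derivatives are determined by $N$ and $f_0$. So only interior estimates are needed.

Fix $(t_0,x_0,v_0)$ with $t_0\in[0,T]$, and let $\Gamma=\bar A(v_0)^{1/2}$. Both $|\Gamma|$ and $|\Gamma^{-1}|$ are $\lesssim\br{v_0}^C$. Following \cite{CSS}, put
\[
\tilde u(s,y,\xi)=u\big(t_0+r^2s,\ x_0+r^2s\,v_{0,1}+r^3(\Gamma y)_1,\ v_0+r\Gamma\xi\big),\qquad r=C^{-1}\br{v_0}^{-C},
\]
with $C$ large. Then $(\partial_s+\xi\cdot\nabla_y)\tilde u=\tilde A:D^2_\xi\tilde u+r^2S$ in $Q_1$. The matrix $\tilde A=\Gamma^{-1}A\Gamma^{-1}$ is uniformly elliptic by Lemma \ref{l:lower}, and $\operatorname{div}_\xi\tilde A=r\Gamma^{-1}b$ is bounded. So (i) applies. If $f$ is regular, then the local H\"older seminorms of $A$ grow at most polynomially in $v$. After increasing $C$, the matrix $\tilde A$ is uniformly H\"older continuous, and (ii) applies. Undoing the change of variables costs a fixed power of $\br{v_0}$, which is absorbed by the rapid decay of $u$ and $S$.
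\end{proof}

\begin{proposition}\label{p:smooth}
All the derivatives $\partial_x^j\partial_v^\beta f$ are regular.
\end{proposition}

\begin{proof}
We show that $u=\partial_x^j\partial_v^\beta f$, $\nabla u$ and $D^2u$ are regular, by induction on $(|\beta|,j)$ in lexicographic order. For $u=f$ we have $S=cf$, and the claim follows from Proposition \ref{p:sup} and two applications of Lemma \ref{l:linear}. In general, Leibniz' rule gives
\[
\cT u=Q(f,u)+Q(u,f)+S' .
\]
Here $S'$ consists of $-\beta_1\partial_x^{j+1}\partial_v^{\beta-e_1}f$ and terms $Q(u',u'')$ in which $u'$ and $u''$ precede $u$. So $S'$ is regular. Since $\|Q(u,f)\|_k\lesssim\|u\|_m$ for every $k$, Lemma \ref{l:max} and Gr\"onwall's lemma show that $u$ is decaying. Then $S=cu+Q(u,f)+S'$ is decaying, and $u$ is regular by Lemma \ref{l:linear}. This makes $S$ regular, and the second part of that lemma completes the induction.
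\end{proof}

\subsection{Conclusion of the proof}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:L}]
\emph{Uniqueness.} The difference $u=f-\tilde f$ of two solutions satisfies $\cT u=Q(f,u)+Q(u,\tilde f)$. Lemma \ref{l:max} with $k=m$ gives $u=0$.

\emph{Existence when $r^2\alpha(r)$ is bounded.} In this step constants may depend on $\alpha$. The kernels defining $A$, $b$ and $c$ are bounded. Write $\|u\|_{s,k}^2=\sum_{|\beta|\le s}\iint\br v^{2k}|\partial_{x,v}^\beta u|^2$. For $g\ge0$, $s\ge3$ and $k\ge2$, solutions of the linear equation $\cT u=Q(g,u)$ satisfy
\begin{equation}\label{e:tame}
\frac{\mathrm d}{\mathrm dt}\|u\|_{s,k}\lesssim(1+\|g\|_{3,2})\|u\|_{s,k}+\|g\|_{s,2}\|u\|_{3,k}+\|g\|_{s-1,2}\|u\|_{s-1,k}.
\end{equation}
To see this, note that $H^1(\T)\subset L^\infty(\T)$. So a derivative of order $j$ of $A[g]$, $b[g]$ or $c[g]$ is bounded in $L^2_xL^\infty_v$ by $C\|g\|_{j,2}$, and in $L^\infty_{x,v}$ by $C\|g\|_{j+1,2}$. This handles the terms involving $c[g]$, and those in which at least two derivatives fall on $A[g]$. If no derivative falls on $A[g]$, integrate by parts and use $A[g]\ge0$. If exactly one derivative $\partial$ does, use the identity
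\[
\iint\omega\,\partial A_{ij}\,U_{ij}\,\partial U=-\iint\partial_j(\omega\,\partial A_{ij})\,U_i\,\partial U+\frac12\iint\partial(\omega\,\partial A_{ij})\,U_iU_j ,
\]
where $\omega=\br v^{2k}$, $U$ is a derivative of $u$ of order at most $s-1$, and subscripts on $U$ denote $v$-derivatives.

The estimate persists when $\epsilon\Delta_{x,v}u$ is added to the equation. Letting $\epsilon\to0$, we see that the linear equation is solvable in $\cS$ and preserves nonnegativity. Define $\cT f^{i+1}=Q(f^i,f^{i+1})$ with $f^{i+1}(0)=f_0$. By \eqref{e:tame}, the iterates are bounded in $\|\cdot\|_{3,2}$ on a time interval determined by $\|f_0\|_{3,2}$. By induction on $s$, they are bounded in every $\|\cdot\|_{s,k}$ on the same interval. They converge in $\|\cdot\|_{0,2}$, because $\|Q(u,g)\|_{0,2}\lesssim\|u\|_{0,2}\|g\|_{3,2}$. The limit is positive by the observation after Lemma \ref{l:lower}. We obtain a smooth solution that can be continued as long as $\|f\|_{3,2}$ stays bounded. By Proposition \ref{p:smooth}, it is global.

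\emph{Existence in general.} Let $\alpha_n=\alpha/(1+r^2\alpha/n)$. Then $r^2\alpha_n$ lies between $\frac12\min(r^2\alpha,n)$ and $\min(r^2\alpha,n)$, and $r|\alpha_n'|\le(2N+2)\alpha_n$. Hence $\alpha_n$ satisfies \eqref{e:H1} and \eqref{e:H2} with a constant that depends only on $N$. By Proposition \ref{p:smooth} and the equation, the corresponding global solutions are bounded in $C^1([0,T];\cS)$ for every $T$, uniformly in $n$. A subsequence converges to a solution with kernel $\alpha$ that obeys the same bounds. It is smooth in $t$ by the equation, and it is positive as before.
\end{proof}

\section{The Vlasov--Poisson--Landau system}\label{s:VPL}

In one dimension the field is bounded by the mass: $|E|\le E_0:=2\kappa\bar\rho$. This is enough in every step of Section \ref{s:L} except those involving $\psi^0$, whose gradient is unbounded. There we modify the multiplier and use that the interaction is repulsive.

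\begin{proof}[Proof of Theorem \ref{t:VPL}]
Replace $\cT$ by $\cT+E\partial_{v_1}$ throughout Section \ref{s:L}, and allow $C$ and $\lesssim$ to depend on $\kappa$. The mass and the entropy identity are unaffected. Since $M_k'$ acquires only a term bounded by $kE_0M_k$, \eqref{e:basic} still holds. In Lemma \ref{l:max}, $\|f\|_m$ is replaced by $1+\|f\|_m$. We go through the remaining changes in order.

\emph{The interaction identity.} Let $\xi=x-y\in(-\frac12,\frac12]$, and allow $\psi$ to depend also on $\xi$. Lemma \ref{l:inter} holds with $\psi$ evaluated at $\xi=0$ in the local term, and with the additional term $\cI_\ell(\dot\psi;g_1,g_2)$, where
\[
\dot\psi=z_1\partial_\xi\psi+E(x)\partial_{v_1}\psi+E(y)\partial_{w_1}\psi .
\]
For $\psi=z_1$ we have $|\dot\psi|\le2E_0$, so \eqref{e:bony} holds. For $\psi=\psi^1$ we have $|\dot\psi|\lesssim\br w^4$. We redefine
\[
\psi^0=\chi(|z|)\frac{z_1}R,\qquad R=\big(|z|^2+\kappa\bar\rho\,\xi^2\big)^{1/2}.
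\]
This agrees with the old multiplier at $\xi=0$, and it satisfies the bounds in \eqref{e:psi0} uniformly in $\kappa$. Since $E(x)-E(y)=\kappa\int_y^x\rho-\kappa\bar\rho\,\xi$, we compute
\begin{equation}\label{e:psidot}
\dot\psi^0=\chi(|z|)\Big[\kappa\Big(\int_y^x\rho\Big)\frac{R^2-z_1^2}{R^3}-\frac{\kappa\bar\rho\,\xi}R\Big]+\big(E(x)-E(y)\big)\frac{z_1}R\,\partial_{z_1}\chi(|z|).
\end{equation}
The first term in the bracket has the sign of $\xi$, and hence that of $S_\ell(\xi)$. The other two terms are bounded. Therefore $S_\ell\,\dot\psi^0\ge-C$.

\emph{Proposition \ref{p:moments}.} The right side of \eqref{e:X} acquires the term $kE_0|I|X$, which is absorbed by taking $|I|$ small. In Step 1, the new terms come from $\dot\psi$ and from $Ef\,\partial_{v_1}\chi_V$. They are $\lesssim\mu^*_V\int_I\mu_V$ for the first pair and $\lesssim\int_I\mu_V$ for the second. Hence \eqref{e:YZ} is unchanged.

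\emph{Propositions \ref{p:rate} and \ref{p:Lp}.} In both proofs we need an upper bound for the local term. So the lower bound $S_\ell\dot\psi^0\ge-C$ suffices, and it adds a constant to the estimate in Proposition \ref{p:rate}. In Proposition \ref{p:Lp}, the evolution of $\iint\beta(f)$ is unaffected by the field. The terms coming from $\dot\psi^0$, $\dot\psi^1$ and $E\,\partial_{v_1}\Omega$ add at most $CY$ to $Y'$. The constant $C_2$ and the threshold $\eta$ do not change.

\emph{Propositions \ref{p:moser} and \ref{p:sup}.} Take $E_0|I|\le\frac14$, and use the cutoff $\zeta=\chi(2|v-v_0|+2E_0(t-t_0))$. It equals $1$ at $v=v_0$ and satisfies $(\partial_t+E\partial_{v_1})\zeta\le0$. The new term in $S$ is nonpositive and is bounded in absolute value by $P(h+\one_{g>1})$. So \eqref{e:S} holds. In Step 3, the term with $\dot\psi$ is $\lesssim\cE^2$. The rest of both proofs is the same.

\emph{Higher regularity.} The two barriers in Lemma \ref{l:lower} remain subsolutions in the presence of a bounded drift, once $C$ and $\mu$ are increased. By Proposition \ref{p:sup} and the continuity equation, $E$ is Lipschitz in $(t,x)$. Extend it by $E(0)$ to negative times. It then enters (i) and (ii) as part of $B$, and Lemma \ref{l:linear} holds. In Proposition \ref{p:smooth}, $S'$ also contains the products of $\partial_x^iE=\kappa\,\partial_x^{i-1}(\rho-\bar\rho)$ with $\partial_{v_1}\partial_x^{j-i}\partial_v^\beta f$, for $1\le i\le j$. These are regular by the induction hypothesis.

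\emph{Existence and uniqueness.} The field $E[g]$ is linear in $g$ and obeys the same bounds as $c[g]$ in Section \ref{s:end}. The term $E[g]\,\partial_{v_1}u$ is therefore compatible with \eqref{e:tame}: integrate by parts when no derivative falls on $E[g]$. The equation for a difference $u$ acquires the source $-E[u]\,\partial_{v_1}\tilde f$. It is controlled by $\|u\|_{0,2}$ in the iteration, and by $\|u\|_m$ in the uniqueness argument. The approximation by $\alpha_n$ concludes the proof as before.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ali} N.~D. Alikakos, $L^p$ bounds of solutions of reaction-diffusion equations, \emph{Comm. Partial Differential Equations} 4 (1979).

\bibitem{Arkeryd} L.~Arkeryd, Existence theorems for certain kinetic equations and large data, \emph{Arch. Rational Mech. Anal.} 103 (1988).

\bibitem{BCGJVY} J.~Bedrossian, J.~Chen, M.~P. Gualdani, S.~Ji, V.~Vicol and J.~Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.

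\bibitem{BGS} J.~Bedrossian, M.~P. Gualdani and S.~Snelson, Non-existence of some approximately self-similar singularities for the Landau, Vlasov--Poisson--Landau, and Boltzmann equations, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{BT} J.~Binney and S.~Tremaine, \emph{Galactic Dynamics}, Princeton University Press, 1987.

\bibitem{BCP} A.~Biryuk, W.~Craig and V.~Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, \emph{C. R. Math. Acad. Sci. Paris} 342 (2006).

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987).

\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

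\bibitem{Cer} C.~Cercignani, Global weak solutions of the Boltzmann equation, \emph{J. Stat. Phys.} 118 (2005).

\bibitem{Chandra} S.~Chandrasekhar, Dynamical friction. I, \emph{Astrophys. J.} 97 (1943).

\bibitem{Chat} S.~Chaturvedi, Local existence for the Landau equation with hard potentials, \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{DV} L.~Desvillettes and C.~Villani, On the spatially homogeneous Landau equation for hard potentials. I, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{Flynn} P.~Flynn, Local well-posedness of the Vlasov--Poisson--Landau system and related models, arXiv:2310.00777.

\bibitem{Glimm} J.~Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).

\bibitem{GH} W.~Golding and C.~Henderson, Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation, arXiv:2608.31071.

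\bibitem{GHS} W.~Golding, C.~Henderson and L.~Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.

\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019).

\bibitem{fuzzy} M.~P. Gualdani, N.~Guillen, N.~Pavlovi\'c, M.~Taskovi\'c and N.~Zamponi, The fuzzy Landau equation: global well-posedness and Fisher information, preprint, 2025.

\bibitem{GS} N.~Guillen and L.~Silvestre, The Landau equation does not blow up, \emph{Acta Math.} 234 (2025).

\bibitem{Guo02} Y.~Guo, The Landau equation in a periodic box, \emph{Comm. Math. Phys.} 231 (2002).

\bibitem{Guo12} Y.~Guo, The Vlasov--Poisson--Landau system in a periodic box, \emph{J. Amer. Math. Soc.} 25 (2012).

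\bibitem{HS} C.~Henderson and S.~Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

\bibitem{HST} C.~Henderson, S.~Snelson and A.~Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation, \emph{J. Differential Equations} 266 (2019).

\bibitem{IM} C.~Imbert and C.~Mouhot, The Schauder estimate in kinetic theory with application to a toy nonlinear model, \emph{Ann. H. Lebesgue} 4 (2021).

\bibitem{JSWZZ} N.~Jiang, F.~Shao, D.~Wei, Z.~Zhang and K.~Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.

\bibitem{Leray} J.~Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933).

\bibitem{Luk} J.~Luk, Stability of vacuum for the Landau equation with moderately soft potentials, \emph{Ann. PDE} 5 (2019).

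\bibitem{Tartar} L.~Tartar, Some existence theorems for semilinear hyperbolic systems in one space variable, MRC Technical Summary Report, University of Wisconsin, 1980.

\bibitem{Villani} C.~Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, \emph{Adv. Differential Equations} 1 (1996).

\bibitem{Zhu} Y.~Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.

\end{thebibliography}

\end{document}
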